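\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\rho}{\varrho}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\kbar}{\overline{k}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
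\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Random hypersurfaces over a surface]
{The Hasse principle for random hypersurfaces over a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $S$ be a smooth projective surface over a finite field.
We prove that almost all families of degree $d$ hypersurfaces in $\PP^n$
over $S$ satisfy the Hasse principle for sections, for all but finitely
many pairs $(d,n)$ with $n\geq d^2$. This is a two-dimensional form of
the conjecture of Poonen and Voloch. For these pairs it follows that more
than $99.99\%$ of hypersurfaces over $\FF_q(t_1,t_2)$ have a rational
point, whereas the theorem of Tsen and Lang requires $n\geq d^3$.
We also bound the least degree of a section.
\end{abstract}
\maketitle
\thispagestyle{empty}
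\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be the function field of a surface over a field $k$. When $k$ is
algebraically closed, the theorem of Tsen and Lang~\cite{Lang} provides a
rational point on every hypersurface of degree $d$ in $\PP^n_K$ with
$n\geq d^2$. When $k$ is finite it requires $n\geq d^3$, and there are
local obstructions throughout the intermediate range. It is natural to ask
whether these are typically the only obstructions. For Fano hypersurfaces
over $\QQ$, the corresponding statement is a conjecture of Poonen and
Voloch~\cite{PV}, which was proved by Browning, Le Boudec and
Sawin~\cite{BLS} and, for cubic surfaces, by Browning and
Zanoli~\cite{BZ}. In this paper we answer the question for sections over a
surface, in the whole range $n\geq d^2$ apart from finitely many pairs
$(d,n)$.

We begin by describing the family. Let $S$ be a smooth, projective,
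geometrically connected surface over $k=\FF_q$, and let $L$ be a very ample
line bundle on $S$. Put $R_u=H^0(S,L^u)$, and write $R_u[\X]_j$ for the
space of forms of degree $j$ in $X_0,\dots,X_n$ with coefficients in $R_u$.
Fix $d\geq2$ and let $\VV(h)=R_h[\X]_d$. Each $F\in\VV(h)$ defines a closed
subscheme $V_F\subset S\times\PP^n$, and we put
\[
 \rho(h)=\frac{\#\{F\in\VV(h):V_F\to S\text{ has a section}\}}{\#\VV(h)}.
\]
Here a section is a morphism defined on all of $S$. In particular, it gives
a point of the generic fibre over $K=k(S)$.

For a closed point $P\in S$, let $\cO_P$ be the completed local ring. Call
a vector in $\cO_P^{n+1}$ \emph{primitive} if one of its coordinates is a
unit. Let $\VV^{\loc}(h)$ be the set of $F\in\VV(h)$ which have a primitive
zero over $\cO_P$ for every $P$. It contains every $F$ for which a section
exists. Let $\rho_P$ be the probability, for the Haar measure, that a form
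of degree $d$ in $n+1$ variables over $\cO_P$ has a primitive zero, and put
\[
 \rho^{\loc}=\prod_P\rho_P.
\]
We shall prove the following result.

\begin{theorem}\label{thm:main}
For all but finitely many pairs $(d,n)$ with $d\geq2$ and $n\geq d^2$, we
have
\[
 \lim_{h\to\infty}\rho(h)
 =\lim_{h\to\infty}\frac{\#\VV^{\loc}(h)}{\#\VV(h)}=\rho^{\loc}>0.
\]
\end{theorem}

Thus $100\%$ of the everywhere locally soluble families have a section.
The field $\FF_q$ is fixed, and there is no restriction on its size or its
characteristic. The finite set of excluded pairs is allowed to depend on
$S$ and $L$. We have not computed it, and we prove nothing about the pairs
that it contains.

The product $\rho^{\loc}$ is very close to $1$. When $S=\PP^2$ we shall see
that $\rho^{\loc}\geq1-8q^{d+1-n}$, which has the following consequence.

\begin{corollary}\label{cor:plane}
Fix $q$. For all but finitely many pairs $(d,n)$ with $d\geq2$ and
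$n\geq d^2$, and for all large $h$, more than $99.99\%$ of the forms of
degree $d$ in $n+1$ variables whose coefficients are polynomials of degree
at most $h$ in $\FF_q[t_1,t_2]$ have a non-trivial zero over
$\FF_q(t_1,t_2)$.
\end{corollary}

This proportion does not tend to $1$ when $n<d^3$. Indeed, let
$\mathrm{N}$ be a norm form for $\FF_{q^d}/\FF_q$, and consider the form
$\sum_{0\leq i,j<d}t_1^it_2^j\,\mathrm{N}(\X_{i,j})$, restricted to $n+1$
of its $d^3$ variables. The valuation which assigns the weights $1$ and
$\sqrt2$ to $t_1$ and $t_2$ shows that every form congruent to it modulo
$(t_1,t_2)^{3d}$ is anisotropic. Note also that a $K$-point need not extend
to a section, since $S$ has dimension two. For $K$-points,
Theorem~\ref{thm:main} therefore gives a lower bound for the density, and
we do not determine its exact value.

We know of no earlier result which gives $K$-points on a positive
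proportion of $\VV(h)$, as $h\to\infty$, for any $d\geq 3$ and $n<d^3$.
Local-global principles over $K$ are known in Galois cohomology, through
work of Kato~\cite{Kato} and of Parimala and Suresh~\cite{PS}. The
geometric meaning of the range $n\geq d^2$ is explained by de Jong, He and
Starr~\cite{dJHS}, who work over an algebraically closed field. Over
$\FF_q(t)$, Hase-Liu~\cite{HL} has made the circle method work for every
smooth hypersurface in quadratically many variables, provided that $q$ is
large and the characteristic exceeds $d$. Browning and Yamagishi~\cite{BY}
have applied the circle method to morphisms of degree $e$ from $\PP^2$ to a
fixed smooth hypersurface. They require more than $2^d(d-1)(de+1)$
variables, while in our problem $e$ must grow with $h$ and the number of
variables is fixed.

Our sections come with a bound on their degree. Call $\x\in R_e^{n+1}$
\emph{primitive} if its coordinates have no common zero on $S$. A primitive
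zero of $F$ defines a section of $V_F\to S$. Let $\mathfrak{M}(F)$ be the
least $e$ for which $F$ has a primitive zero in $R_e^{n+1}$, with
$\mathfrak{M}(F)=\infty$ if there is none.

\begin{theorem}\label{thm:degree}
There is a constant $d_0$, depending only on $S$ and $L$, with the
following property. If $d\geq d_0$, $n\geq d^2$ and
$\lambda>1/(\sqrt{n+1}-d)$, then
\[
 \lim_{h\to\infty}
 \frac{\#\{F\in\VV(h):\mathfrak{M}(F)\leq\lambda h\}}{\#\VV(h)}
 =\rho^{\loc}.
\]
\end{theorem}

The equation $F(\x)=0$ amounts to $\dim R_{de+h}$ equations over $k$ in
$(n+1)\dim R_e$ unknowns. The condition on $\lambda$ says that, to leading
order, the unknowns outnumber the equations when $e\sim\lambda h$. Such a
$\lambda$ exists precisely when $n\geq d^2$. Thus both ranges are the ones
predicted by counting parameters, although we do not prove that they are
necessary.

\subsection*{Outline of the argument}

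As in~\cite{BLS}, we compare the number of solutions with a localised count
by means of a variance estimate. We restrict both counts to \emph{good}
vectors, and we control pairs of good vectors by writing down products of
forms. These two devices are used over $\QQ$ by Zanoli~\cite{Zanoli} and by
Browning and Zanoli~\cite[Section~2]{BZ}.

There are two difficulties over a surface. The first is that $F(\x)$ need
not be equidistributed in $R_{de+h}$ as $F$ varies, even if $\x$ is
primitive. When $n=d^2$ we must take $e$ of size about $2dh$, and then even
the forms $x_iX_j-x_jX_i$ have coefficients of too large a degree to be of
use. We shall call $\x$ good if the products $x_ix_j$ generate $R_{a+2e}$
with coefficients in $R_a$, for a suitable $a\leq h/3$.
Lemma~\ref{lem:products} shows that this controls the joint distribution of
$F(\x)$ and $F(\y)$. The main step is Proposition~\ref{prop:good}, which
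says that almost all primitive vectors are good. To prove it we sort the
linear functionals on $R_{a+2e}$ by the rank of the associated
multiplication pairing, an invariant used over $\FF_q(t)$ in~\cite{HL}.

The second difficulty is that the sections defined by $\x$ and $\y$ can
agree along a complicated subscheme of $S$, which may contain curves and
embedded points. Section~\ref{sec:hilbert} shows that all such subschemes
can be counted in terms of a single value of their Hilbert function. This
leads to the variance estimate in Section~\ref{sec:variance}. The local
densities are studied in Section~\ref{sec:local}, and the theorems are
deduced in Section~\ref{sec:deduction}. Throughout, closed points of small
degree are treated separately from the rest, as in Poonen's
sieve~\cite{Poonen}.

\subsection*{Notation}

We put $m=n+1$. Implied constants, and the positive constants
$c,c_0,c_1,\dots$, depend only on the surface $S/k$ and on $L$. In
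particular, they do not depend on $d$ or $n$. The integer $h$ is taken to
be sufficiently large in terms of all the parameters that have been fixed.
Probabilities and expectations refer to the uniform measure on a finite
set, or to the Haar probability measure.

We write $\fm_P$ for the maximal ideal at $P$, and $q_P=q^{\deg P}$. For an
ideal sheaf $\cI$ we put $\cI(u)=\cI\otimes L^u$. The length of a finite
$k$-scheme $Z$ is $\ell(Z)=\dim_kH^0(Z,\cO_Z)$. The product of two
subspaces of $R=\bigoplus_uR_u$ is the span of the products of their
elements. Statements about dimensions and spans may be checked over $\kbar$,
and we do this freely.

\section{Bounds for Hilbert functions}\label{sec:hilbert}

For a closed subscheme $Z\subset S$, put
\[
 H_Z(u)=\dim R_u-\dim H^0(\cI_Z(u)).
\]
We say that $Z$ is \emph{defined in degree $u$} if it is the scheme of
common zeros of a subspace of $R_u$. The zero subspace gives $Z=S$. If
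$Z\neq S$, there is a unique factorisation
\begin{equation}\label{eq:factor}
 \cI_Z=\cO_S(-C)\,\cI_{Z_0},
\end{equation}
where $C$ is an effective divisor and $Z_0$ is finite.

\begin{lemma}\label{lem:cover}
There is a constant $v_0$ with the following property. Let
$u\geq v\geq v_0$, and let $I_v\subset R_v$ and $I_u\subset R_u$ be
subspaces with $R_{u-v}I_v\subset I_u$. Then
\[
 \codim I_u\ll(u/v)^2\codim I_v.
\]
In particular, $H_Z(u)\ll(u/v)^2H_Z(v)$ for every closed subscheme $Z$.
\end{lemma}

\begin{proof}
We work over $\kbar$. It is enough to write $R_u$ as a sum of $O((u/v)^2)$
subspaces $gR_v$ with $g\in R_{u-v}$. Choose $z_0,z_1,z_2\in R_1$ without a
common zero. Then $R$ is a finite module over $\kbar[z_0,z_1,z_2]$,
generated in degrees at most $c$, say. Thus $R_u$ is spanned by elements
$f\z^\alpha$ with $\deg f\leq c$.

Take $v_0=4c+4$ and $w=\lfloor v/4\rfloor$. Write $\alpha=w\beta+\alpha'$
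with $0\leq\alpha_i'<w$. Then $f\z^{\alpha'}$ has degree at most $v$, so
that
\[
 u-v\leq w(\beta_0+\beta_1+\beta_2)\leq u.
\]
There are $O((u/v)^2)$ such triples $\beta$. For each of them choose a
monomial $g_\beta$ of degree $u-v$ dividing $\z^{w\beta}$. Then
$f\z^\alpha\in g_\beta R_v$.
\end{proof}

The next lemma uses Fujita's vanishing theorem~\cite{Fujita}, which is
valid in every characteristic. It provides an integer $j_0$ such that
$H^i(S,L^j\otimes B)=0$ for all $i>0$, all $j\geq j_0$ and all nef line
bundles $B$.

\begin{lemma}\label{lem:saturate}
There is an integer $c_0\geq3$ with the following property. Let $u\geq1$,
let $Z$ be defined by a subspace $U\subset R_u$, and let $T\geq c_0u$. Then
\begin{equation}\label{eq:saturate}
 UR_{T-u}=H^0(\cI_Z(T)).
\end{equation}
If $Z\neq S$ then, in the notation of~\eqref{eq:factor},
\begin{equation}\label{eq:hilbert}
 H_Z(T)\asymp(L\cdot C)T+\ell(Z_0).
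\end{equation}
\end{lemma}

\begin{proof}
We may assume that $U\neq0$, and we work over $\kbar$. Put $M=L^u(-C)$ and
$B=L^{T-u}$, and regard $U$ as a subspace of $H^0(M)$ with base scheme
$Z_0$. We have $L\cdot C\leq u(L\cdot L)$. By Kleiman's criterion, the
numerical class of an effective divisor $C$ has norm $O(L\cdot C)$. Hence,
if $c_0$ is large enough, Fujita's theorem shows that $L^T$ and the bundles
$B\otimes M^i$ with $-2\leq i\leq1$ have no higher cohomology.

Choose $f,g\in U$ whose scheme $Y$ of common zeros, as sections of $M$, is
finite. Twisting the Koszul sequence
\[
 0\to M^{-2}\to M^{-1}\oplus M^{-1}\to\cI_Y\to0
\]
by $B\otimes M$ and by $B$, we obtain
\[
 H^0(\cI_Y\otimes B\otimes M)=fH^0(B)+gH^0(B)
\]
and $H^1(\cI_Y\otimes B\otimes M)=H^1(\cI_Y\otimes B)=0$. In particular,
$H^0(B)\to H^0(B|_Y)$ is onto. Since $U$ generates $\cI_{Z_0}\otimes M$, it
follows that $UH^0(B)$ maps onto the sections of
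$(\cI_{Z_0}/\cI_Y)\otimes B\otimes M$. It also contains the sections of
$\cI_Y\otimes B\otimes M$. Therefore
$UH^0(B)=H^0(\cI_{Z_0}\otimes B\otimes M)$, which is~\eqref{eq:saturate}.

The restriction of $H^0(B\otimes M)$ to $Y$, and hence to $Z_0$, is onto.
The Riemann--Roch theorem now gives
\[
 H_Z(T)=(L\cdot C)T-\tfrac12(C\cdot C+K_S\cdot C)+\ell(Z_0).
\]
The middle term is $O((L\cdot C)^2)=O((L\cdot C)u)$, and
so~\eqref{eq:hilbert} follows on enlarging $c_0$.
\end{proof}

Let $Z\neq S$ be defined in degree $u\geq v_0$. Lemma~\ref{lem:cover} gives
$H_Z(c_0u)\ll H_Z(u)$. It then follows from~\eqref{eq:hilbert} that
\begin{equation}\label{eq:size}
 (L\cdot C)u+\ell(Z_0)\ll H_Z(u),
\end{equation}
and that
\begin{equation}\label{eq:linear}
 H_Z(T)\ll(T/u)H_Z(u)\qquad\text{for }T\geq c_0u.
\end{equation}

We shall also need to count ideals. Let $b_P(j)$ be the number of ideals of
index $q_P^j$ in $\cO_P\cong\FF_{q_P}[[t_1,t_2]]$. A theorem of
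Lustig~\cite{Lustig} states that
\[
 \sum_{j\geq0}b_P(j)z^j=\prod_{i\geq1}(1-q_P^{i-1}z^i)^{-1}.
\]
Since $j$ has at most $2^j$ partitions, we deduce that
\begin{equation}\label{eq:ideals}
 b_P(j)\leq(2q_P)^j.
\end{equation}

\begin{lemma}\label{lem:count}
Let $u\geq v_0$ and $r\geq1$. There are at most $q^{O(r)}$ subschemes $Z$
defined in degree $u$ with $H_Z(u)\leq r$. For fixed $r$ and sufficiently
large $u$, each of them is finite of length $O(r)$.
\end{lemma}

\begin{proof}
Suppose that $Z\neq S$. By~\eqref{eq:size} we have $\ell(Z_0)\ll r$ and
$L\cdot C\ll r/u$. This proves the second assertion, since
$H_S(u)\to\infty$. We also have $L\cdot C\ll u$, whence
$(L\cdot C)^2\ll r$.

The effective divisors with $L\cdot C\leq j$ lie in $(j+1)^{O(1)}$
numerical classes. As $k$ is finite, each class contains $O(1)$ line
bundles. Repeated restriction to a smooth hyperplane section over $\kbar$
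gives $h^0(\cO_S(C))\leq(j+1)^2$. Thus there are $q^{O(r)}$ choices for
$C$. Since $\#S(\FF_{q^i})\ll q^{2i}$, there are $q^{O(r)}$ effective
zero-cycles of degree $O(r)$. By~\eqref{eq:ideals}, each of them arises
from at most $q^{O(r)}$ finite subschemes $Z_0$.
\end{proof}

\section{Good vectors}\label{sec:good}

From now on $d_0$ is a sufficiently large constant, and $n_0$ is
sufficiently large in terms of $d_0$. We assume that $n\geq d^2$, and we
work in one of the following two cases.
\begin{itemize}
\item[(I)] We have $d\geq d_0$ and $e=\lfloor\lambda h\rfloor$, where
$\lambda$ is fixed and $1/(\sqrt m-d)<\lambda\leq3d$.
\item[(II)] We have $2\leq d<d_0$, $n\geq n_0$ and
$e=\lfloor h/(2c_0)\rfloor$.
\end{itemize}
The range for $\lambda$ is not empty, since
$1/(\sqrt m-d)\leq\sqrt{d^2+1}+d<3d$. In both cases $m$ exceeds any
prescribed constant. Put $D=de+h$. Then
\begin{equation}\label{eq:D}
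 D\geq2c_0e,\qquad\lim_{h\to\infty}D/e<\sqrt m.
\end{equation}
Since $\dim R_u\sim\frac12(L\cdot L)u^2$, it follows that
\begin{equation}\label{eq:mu}
 \mu=\frac{(\#R_e)^m}{\#R_D}\to\infty\qquad\text{as }h\to\infty.
\end{equation}

For $\x\in R_e^m$, define
\[
 E_\x(b,j)=\{G(\x):G\in R_b[\X]_j\}\subset R_{b+je}.
\]
In case (I) we put $a=\min\{\lfloor h/3\rfloor,\lfloor e/c_0\rfloor\}$, so
that
\begin{equation}\label{eq:a}
 c_0a\leq e\leq10da,
\end{equation}
and we call $\x$ \emph{good} if it is primitive and
$E_\x(a,2)=R_{a+2e}$. In case (II) every primitive vector is called good.

For $\x,\y\in R_e^m$, let $Z_{\x,\y}\subset S$ be the subscheme defined, in
degree $2e$, by the minors $x_iy_j-x_jy_i$.

\begin{lemma}\label{lem:products}
Fix an ideal sheaf $\fa\subset\cO_S$ of finite colength. Then the following
hold for all large $h$ and all good $\x,\y$.
\begin{itemize}
\item[(i)] The map $F\mapsto F(\x)$ sends the forms of degree $d$ with
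coefficients in $H^0(\fa(h))$ onto $H^0(\fa(D))$.
\item[(ii)] The space $\{F(\y):F\in\VV(h),\ F(\x)=0\}$ contains
$H^0(\cI_Z(D))$, where $Z=Z_{\x,\y}$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with case (I). Suppose that $f_0,f_1,f_2\in R_w\otimes\kbar$ have
no common zero. The Koszul complex shows that $\sum_if_iR_{T-w}=R_T$ over
$\kbar$, provided that $H^1(L^{T-2w})=H^2(L^{T-3w})=0$. This holds as soon
as $T-3w$ is large. We apply this to three general elements of $R_1$, and
to three general linear combinations of the $x_i$. Starting from
$E_\x(a,2)=R_{a+2e}$, it follows by induction that
\begin{equation}\label{eq:onto}
 E_\x(b,j)=R_{b+je}\qquad\text{for all }b\geq a\text{ and }j\geq2.
\end{equation}
Choose $u\geq1$ such that $\fa(u)$ is globally generated. By
\eqref{eq:onto} and~\eqref{eq:saturate},
\[
 H^0(\fa(u))E_\x(h-u,d)=H^0(\fa(u))R_{D-u}=H^0(\fa(D)),
\]
which proves (i).

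Let $\Gamma\subset S\times\PP^n$ be the graph of $\x$, and write
$\cO(b,j)=L^b\boxtimes\cO(j)$. We claim that $\cI_\Gamma\otimes\cO(a+1,3)$
is globally generated. By Mumford's regularity
theorem~\cite[Lecture~14]{Mumford}, applied with the very ample bundle
$\cO(1,1)$, it is enough to check that
\[
 H^i(\cI_\Gamma\otimes\cO(a+1-i,3-i))=0\qquad\text{for }1\leq i\leq n+2.
\]
The line bundles occurring here have no higher cohomology, by the
K\"unneth formula. For $i=1$ the group is therefore $R_{a+2e}/E_\x(a,2)$,
which is zero. For $i\geq2$ it is $H^{i-1}(S,L^{a+1-i+(3-i)e})$. This
vanishes by Serre's theorem if $i\leq3$, and for reasons of dimension if
$i\geq4$. The claim follows.

Locally, $\cI_\Gamma$ is generated by the forms $x_iX_j-x_jX_i$. On pulling
back along the graph of $\y$, we see that $Z$ is defined by the space
\[
 U=\{G(\y):G\in R_{a+1}[\X]_3,\ G(\x)=0\}\subset R_{v},
\]
where $v=a+1+3e\leq4e$. For any such $G$ and any
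$G'\in R_{h-a-1}[\X]_{d-3}$, the product $GG'$ lies in $\VV(h)$ and
vanishes at $\x$. Applying~\eqref{eq:onto} to $\y$, we deduce that the
space in (ii) contains $UR_{D-v}$. As $D\geq d_0e\geq c_0v$, this equals
$H^0(\cI_Z(D))$ by~\eqref{eq:saturate}.

In case (II), it follows directly from~\eqref{eq:saturate} that
$E_\x(b,j)=R_{b+je}$ for all $b\geq(c_0-1)e$ and $j\geq0$. This gives (i)
as before. For (ii) we use the products $(x_iX_j-x_jX_i)G'$ with
$G'\in R_{h-e}[\X]_{d-1}$, and apply~\eqref{eq:saturate} with $u=2e$. This
is permissible by~\eqref{eq:D}.
\end{proof}

We next show that little is lost by restricting to good vectors.

\begin{proposition}\label{prop:good}
The probability that $\x\in R_e^m$ is primitive but not good tends to zero
as $h\to\infty$.
\end{proposition}

\begin{proof}
We may assume that we are in case (I). Put $T=a+2e$. If $\x$ is primitive
but not good, then some non-zero linear functional $\chi$ on $R_T$ vanishes
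on $E_\x(a,2)$. We shall take a union bound over $\chi$. For
$0\leq v\leq T$, put
\[
 I_v=\{f\in R_v:\chi(fR_{T-v})=0\},\qquad A_v=R_v/I_v.
\]
Then $R_wI_v\subset I_{v+w}$ whenever $v+w\leq T$, and $\chi$ induces a
perfect pairing between $A_v$ and $A_{T-v}$. We call
\[
 r=\dim A_e=\dim A_{a+e}
\]
the \emph{rank} of $\chi$.

\smallskip
\emph{Step 1: the number of functionals of given rank.}
Put $u=\lfloor T/c_0\rfloor$, and let $Z$ be the subscheme defined by
$I_u$. Since $e\leq T-u\leq3e$, Lemma~\ref{lem:cover} gives
\[
 H_Z(T)\ll H_Z(u)\leq\dim A_u=\dim A_{T-u}\ll r.
\]
By~\eqref{eq:saturate}, $\chi$ vanishes on $I_uR_{T-u}=H^0(\cI_Z(T))$. In
particular $r\geq1$, since $\chi\neq0$. Lemma~\ref{lem:count} leaves
$q^{O(r)}$ choices for $Z$, and there are at most $q^{H_Z(T)}$ choices of
$\chi$ for each. Hence there are at most $q^{c_1r}$ functionals of rank
$r$, for some constant $c_1$.

\smallskip
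\emph{Step 2: functionals of bounded rank.}
Fix $r_0$ and suppose that $r\leq r_0$. For large $h$,
Lemma~\ref{lem:count} shows that $Z$ is one of a fixed finite list of
finite subschemes. Thus $R_a\to H^0(L^a|_Z)$ is onto. If $\x$ is primitive,
it follows that $\sum_ix_i^2R_a$ maps onto $H^0(L^T|_Z)$, so that
\[
 E_\x(a,2)+H^0(\cI_Z(T))=R_T.
\]
Hence $\chi$ does not vanish on $E_\x(a,2)$.

To complete the proof, it is now enough to show that
\begin{equation}\label{eq:goal}
 \Prob_\x\bigl(\chi\text{ vanishes on }E_\x(a,2)\bigr)
 \leq(3^m+1)q^{-2c_1r}
\end{equation}
for every $\chi$ of rank $r$. Indeed, the probability in the proposition is
then at most $(3^m+1)\sum_{r>r_0}q^{-c_1r}$ for large $h$, and $r_0$ is
arbitrary. For the proof of~\eqref{eq:goal} we put
\[
 s=\lfloor d^2/(16c_1)\rfloor,\qquad\kappa=r/(4s).
\]

\smallskip
\emph{Step 3: random elements of $R_a$.}
For $\g=(g_1,\dots,g_s)\in R_a^s$, let
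$U_\g=\sum_jg_jR_e\subset R_{a+e}$. We claim that
\begin{equation}\label{eq:g}
 \Prob_\g(\codim U_\g\geq r/2)\leq2q^{-c_2r},
\end{equation}
for a constant $c_2$ with $0<c_2\leq1/4$. Let $Y$ be the subscheme defined
by $\g$. It follows from~\eqref{eq:a}, \eqref{eq:saturate} and
Lemma~\ref{lem:cover} that
\[
 \codim U_\g=H_Y(a+e)\ll d^2H_Y(a).
\]
Thus the event in~\eqref{eq:g} forces $H_Y(a)\geq cr/d^2$. A given $Y$
occurs with probability at most $q^{-sH_Y(a)}$. As $s$ is large,
Lemma~\ref{lem:count} bounds the probability in~\eqref{eq:g} by
\[
 \sum_{j\geq cr/d^2}q^{-sj/2}\leq2q^{-csr/(2d^2)}.
\]
Since $s\gg d^2$, this proves the claim.

\smallskip
\emph{Step 4: the effect of one coordinate.}
Let $W\subset A_{a+e}$ be a subspace with $\dim W<\kappa$. For $z\in R_e$,
let $\delta(z)$ be the rank of the map $R_a\to A_{a+e}/W$ given by
multiplication by $z$. Then
\[
 \EE_z\,q^{-s\delta(z)}=\Prob_{z,\g}(zg_1,\dots,zg_s\in W).
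\]
Fix $\g$ with $\codim U_\g<r/2$, and consider the map $R_e\to A_{a+e}^s$
given by $z\mapsto(zg_j)_j$. Its kernel is $\{z:\chi(zU_\g)=0\}$. Its rank
is therefore the dimension of the image of $U_\g$ in $A_{a+e}$, which
exceeds $r/2$. After dividing out by $W^s$, the rank still exceeds
$r/2-s\kappa=r/4$. Together with~\eqref{eq:g}, this gives
\begin{equation}\label{eq:increment}
 \EE_z\,q^{-s\delta(z)}\leq2q^{-c_2r}+q^{-r/4}\leq3q^{-c_2r}.
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
Let $W_i$ be the image of $x_0R_a+\dots+x_{i-1}R_a$ in $A_{a+e}$. On
revealing the coordinates of $\x$ one at a time, we deduce
from~\eqref{eq:increment} that
\[
 \EE\bigl(q^{-s\dim W_i}\one_{\dim W_i<\kappa}\bigr)\leq(3q^{-c_2r})^i.
\]
Take $i=\lfloor m/2\rfloor$. Since $m$ is large, we obtain
\[
 \Prob(\dim W_i<\kappa)\leq q^{r/4}(3q^{-c_2r})^i\leq3^mq^{-2c_1r}.
\]
If $\chi$ vanishes on $E_\x(a,2)$, then each of the remaining $m-i$
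coordinates is orthogonal to $W_i$. When $\dim W_i\geq\kappa$, this has
conditional probability at most
\[
 q^{-m\kappa/2}=q^{-mr/(8s)}\leq q^{-2c_1r},
\]
because $m>d^2\geq16c_1s$. This establishes~\eqref{eq:goal}.
\end{proof}

For an integer $\nu\geq1$, define the ideal sheaf
\[
 \fa_\nu=\prod_{\deg P\leq\nu}\fm_P^\nu.
\]
For large $h$, the spaces $R_e$, $R_h$ and $R_D$ map onto their groups of
residue classes modulo $\fa_\nu$. Call a residue class of vectors
\emph{primitive} if it is non-zero at every point of degree at most $\nu$.

\begin{lemma}\label{lem:classes}
Fix $\nu$. For large $h$, at least half of the vectors in each primitive
residue class of $R_e^m$ modulo $\fa_\nu$ are good.
\end{lemma}

\begin{proof}
Let $Z$ be the scheme of common zeros of the coordinates of $\x$. A given
$Z$ occurs with probability at most $q^{-mH_Z(e)}$. Since $m$ is large,
Lemma~\ref{lem:count} gives $\Prob(H_Z(e)>r)\leq q^{-r}$ for every positive
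integer $r$. We may therefore fix $r$, in terms of $\nu$, so that this
event accounts for at most $1/8$ of any residue class.

If $H_Z(e)\leq r$ and $h$ is large, then $Z$ is supported at points of
degree $O(r)$, of which there are finitely many. Within a primitive class,
$\x$ does not vanish at points of degree at most $\nu$, and it vanishes at
any other of these points $P$ with probability $q_P^{-m}$. We have
$\sum_Pq_P^{-m}\leq1/8$, as $m$ is large. Thus at least $3/4$ of the class
consists of primitive vectors, and it remains to apply
Proposition~\ref{prop:good}.
\end{proof}

\section{The local densities}\label{sec:local}

For a form $F$ of degree $d$ over $\cO_P$, put
\[
 \sigma_{P,\nu}(F)=\#(\cO_P/\fm_P^\nu)\,
 \Prob\bigl(\x\in\cO_P^m\text{ is primitive and }F(\x)\in\fm_P^\nu\bigr).
\]
For $F\in\VV(h)$ this does not depend on the choice of a trivialisation of
$L$ at $P$, and we define
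\[
 \fS_\nu(F)=\prod_{\deg P\leq\nu}\sigma_{P,\nu}(F).
\]
We require a lower bound for $\fS_\nu(F)$ which is uniform in $\nu$. Since
$\cO_P$ has dimension two, a zero with non-zero gradient is not enough for
this. The partial derivatives must also have no common factor.

\begin{lemma}\label{lem:hensel}
For almost every form $F$ over $\cO_P$ which has a primitive zero, we have
$\inf_\nu\sigma_{P,\nu}(F)>0$.
\end{lemma}

\begin{proof}
We first show that the following forms constitute a null set: those with a
primitive zero $\x$ at which all partial derivatives are divisible by some
prime element $f$. Given such a form, choose $t\in\fm_P$ not divisible by
$f$. The ideals $I=(f,t^i)$ have arbitrarily large finite index. If $I$ has
index $q_P^j$, then $I^2$ has index $q_P^{3j}$, because $I/I^2$ is free of
rank two over $\cO_P/I$. Moreover, for every $\x'\equiv\x\bmod I$ we have
\begin{equation}\label{eq:singular}
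 F(\x')\in I^2,\qquad\nabla F(\x')\equiv\mathbf{0}\bmod I.
\end{equation}
For fixed $I$ and fixed primitive $\x'$, the
conditions~\eqref{eq:singular} hold with probability $q_P^{-(n+3)j}$, as
one sees by moving $\x'$ to $(1,0,\dots,0)$. It is enough to let $\x'$ run
over one lift of each point of $\PP^n(\cO_P/I)$, and there are at most
$mq_P^{nj}$ of these. By~\eqref{eq:ideals}, our set has outer measure at
most $m\sum_{j\geq J}(2q_P^{-2})^j$ for every $J$. It is therefore null.

We may now assume that $F$ has a primitive zero $\x_0$ at which the partial
derivatives generate an ideal $\fg$ containing $\fm_P^b$, for some
$b\geq0$. By Nakayama's lemma, they generate the same ideal at every point
of the ball $\mathcal{B}=\x_0+\fm_P^{b+1}\cO_P^m$. Let $\nu\geq2b+1$, and
let $\x\in\mathcal{B}$ satisfy $F(\x)\in\fm_P^\nu$. Then
\[
 F(\x+\z)\equiv F(\x)+\nabla F(\x)\cdot\z\bmod\fm_P^{\nu+1}
 \qquad\text{for }\z\in\fm_P^{\nu-b}\cO_P^m.
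\]
As $\z$ varies, this is uniformly distributed in
$\fg\fm_P^{\nu-b}/\fm_P^{\nu+1}$, a group which contains
$\fm_P^\nu/\fm_P^{\nu+1}$. Hence $\mathcal{B}$ contributes equally to
$\sigma_{P,\nu}(F)$ and to $\sigma_{P,\nu+1}(F)$. Its contribution is
positive for every $\nu$, since $F(\x_0)=0$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:local}
For each $\varepsilon>0$ there exists $\delta>0$ such that
\[
 \Prob_{F\in\VV(h)}\bigl(\fS_\nu(F)\geq\delta\bigr)
 \geq\rho^{\loc}-\varepsilon
\]
for all large $\nu$, provided that $h$ is large in terms of $\nu$.
\end{proposition}

\begin{proof}
The form $F$ is equidistributed modulo $\fa_\nu$, so we may treat its
images at the points $P$ as independent Haar-random forms. Clearly
$\EE\,\sigma_{P,\nu}=1-q_P^{-m}$.

To bound the second moment, take primitive $\x,\y\in\cO_P^m$ and move $\x$
to $(1,0,\dots,0)$. Let $J=(y_1,\dots,y_n)+\fm_P^\nu$. Given that
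$F(\x)\in\fm_P^\nu$, the value $F(\y)$ is uniformly distributed in
$J/\fm_P^\nu$. Thus $\EE\,\sigma_{P,\nu}^2$ is at most the expected index
of $J$. A given ideal of index $q_P^j$ contains $y_1,\dots,y_n$ with
probability $q_P^{-nj}$, and so~\eqref{eq:ideals} gives
\[
 \EE\,\sigma_{P,\nu}^2\leq1+\sum_{j\geq1}(2q_P^{2-n})^j=1+O(q_P^{2-n}).
\]
The sum $\sum_Pq_P^{2-n}$ converges. By Chebyshev's inequality we can
therefore fix $w$ such that, for every $\nu\geq w$, the product of
$\sigma_{P,\nu}(F)$ over $w<\deg P\leq\nu$ is at least $1/2$ with
probability at least $1-\varepsilon/2$.

By Lemma~\ref{lem:hensel}, there exists $\delta>0$ such that
$\prod_{\deg P\leq w}\inf_\nu\sigma_{P,\nu}(F)\geq2\delta$ with probability
at least $\prod_{\deg P\leq w}\rho_P-\varepsilon/2$. The proposition
follows.
\end{proof}

Finally, we record a lower bound for the local probabilities.

\begin{lemma}\label{lem:rho}
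We have $\rho_P\geq1-2q_P^{d-m}$.
\end{lemma}

\begin{proof}
By Warning's second theorem~\cite{Warning}, a form of degree $d$ in $m>d$
variables over $\FF_{q_P}$ has at least $q_P^{m-d}$ zeros. The reduction of
$F$ therefore has at least $q_P^{m-d-1}$ projective zeros. If $F$ has no
primitive zero, then all of them are singular, by Hensel's lemma. A given
point is a singular zero with probability $q_P^{-m}$, so that the expected
number of singular projective zeros is at most $2/q_P$. The result now
follows from Markov's inequality.
\end{proof}

\section{The variance estimate}\label{sec:variance}

Fix $\nu$, put $\fa=\fa_\nu$, and let $\Delta=\#H^0(S,\cO_S/\fa)$. For
$F\in\VV(h)$ define
\begin{align*}
 N_F&=\#\{\x\in R_e^m\text{ good}:F(\x)=0\},\\
 N_F^{\loc}&=\frac{\Delta}{\#R_D}\,
 \#\{\x\in R_e^m\text{ good}:F(\x)\equiv0\bmod\fa\}.
\end{align*}
Recalling the definition~\eqref{eq:mu} of $\mu$, we see from
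Lemma~\ref{lem:classes} that
\begin{equation}\label{eq:lower}
 N_F^{\loc}\geq\tfrac12\mu\,\fS_\nu(F).
\end{equation}
We first bound the contribution from the pairs whose intersection is not
visible modulo $\fa$.

\begin{lemma}\label{lem:tail}
There is a constant $c_3>0$ such that, for large $h$ and every primitive
$\x\in R_e^m$, we have
\[
 \EE_{\y\in R_e^m}\bigl(q^{H_Z(D)}\one_{\fa\not\subset\cI_Z}\bigr)
 \leq2q^{-c_3\nu}+\frac q\mu,
\]
where $Z=Z_{\x,\y}$.
\end{lemma}

\begin{proof}
If $Z=S$, then $\y$ is a multiple of $\x$ by a global function on $S$.
There are $q$ such vectors, and together they contribute $q/\mu$.

Now fix a subscheme $Z\neq S$ defined in degree $2e$, and put $r=H_Z(2e)$.
Consider the space of $\y$ for which all the minors $x_iy_j-x_jy_i$ vanish
on $Z$. After a linear change of coordinates over $\kbar$, we may assume
that $x_0,x_1,x_2$ have no common zero. The restriction of such a $\y$ to
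$Z$ is then determined by the restrictions of $y_0,y_1,y_2$. Hence this
space has codimension at least $(m-3)H_Z(e)$ in $R_e^m$. By
Lemma~\ref{lem:cover}, it follows that
\[
 \Prob_\y(Z_{\x,\y}=Z)\leq q^{-c(m-3)r}.
\]
On the other hand, \eqref{eq:linear} and~\eqref{eq:D} give
$H_Z(D)\ll\sqrt m\,r$. By Lemma~\ref{lem:count}, the subschemes with a
given value of $r\geq1$ contribute at most
\[
 q^{O(\sqrt m\,r)-c(m-3)r}\leq q^{-r},
\]
since $m$ is large.

If $\fa\not\subset\cI_Z$, then either $Z$ contains a curve or $Z$ is finite
of length greater than $\nu$. Since $e\geq\nu$, it follows
from~\eqref{eq:size} that $r\geq c_3\nu$ in both cases. Summing over $r$
completes the proof.
\end{proof}

\begin{proposition}\label{prop:variance}
For fixed $\nu$ and large $h$, we have
\[
 \EE_{F\in\VV(h)}\bigl(N_F-N_F^{\loc}\bigr)^2
 \leq\mu^2\Bigl(2q^{-c_3\nu}+\frac q\mu\Bigr).
\]
\end{proposition}

\begin{proof}
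Let $F$ vary in a residue class modulo $\fa$, and let $\x$ be good. By
Lemma~\ref{lem:products}(i), the value $F(\x)$ is uniformly distributed in
a coset of $H^0(\fa(D))$, a group of order $\#R_D/\Delta$. Thus
$N_F^{\loc}$ is the average of $N_F$ over the residue class of $F$, and
\begin{equation}\label{eq:orthogonal}
 \EE\bigl(N_F-N_F^{\loc}\bigr)^2=\EE\,N_F^2-\EE\,(N_F^{\loc})^2.
\end{equation}
We expand both moments as sums over pairs of good vectors $\x,\y$, and
write $Z=Z_{\x,\y}$.

By Lemma~\ref{lem:products}(i) for the unit ideal, we have $F(\x)=0$ with
probability $1/\#R_D$. By Lemma~\ref{lem:products}(ii), the conditional
probability that $F(\y)=0$ is at most $q^{H_Z(D)}/\#R_D$. The contribution
of the pair to $\EE\,N_F^2$ is therefore at most
\begin{equation}\label{eq:pair}
 q^{H_Z(D)}/(\#R_D)^2.
\end{equation}

Suppose that $\fa\subset\cI_Z$. On $Z$ we have $\y=\theta\x$ for some
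function $\theta$, and so $F(\y)=\theta^dF(\x)$ on $Z$. The image of the
linear map $F\mapsto(F(\x),F(\y))\bmod\fa$ thus has at most
$\Delta^2q^{-\ell(Z)}$ elements. It follows that the pair contributes at
least $q^{\ell(Z)}/(\#R_D)^2$ to $\EE\,(N_F^{\loc})^2$. Since
$H_Z(D)\leq\ell(Z)$, its net contribution to~\eqref{eq:orthogonal} is not
positive.

For the remaining pairs we discard the contribution to
$\EE\,(N_F^{\loc})^2$, and we sum~\eqref{eq:pair} using
Lemma~\ref{lem:tail}.
\end{proof}

\section{Proofs of the main results}\label{sec:deduction}

The preceding estimates combine to give the following statement.

\begin{proposition}\label{prop:main}
In each of the cases \textup{(I)} and \textup{(II)}, we have
\[
 \limsup_{h\to\infty}\frac{\#\VV^{\loc}(h)}{\#\VV(h)}\leq\rho^{\loc}
 \leq\liminf_{h\to\infty}\Prob_{F\in\VV(h)}(N_F>0).
\]
\end{proposition}

\begin{proof}
Let $\rho_{P,j}$ be the probability that a form over $\cO_P$ has a
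primitive zero modulo $\fm_P^j$. By compactness, $\rho_{P,j}$ decreases to
$\rho_P$ as $j\to\infty$. For fixed $w$ and $j$, and for large $h$, the
proportion of locally soluble forms is at most
$\prod_{\deg P\leq w}\rho_{P,j}$. Letting $j$ and then $w$ tend to infinity
gives the first inequality.

For the second, let $\varepsilon>0$ and take $\delta$ as in
Proposition~\ref{prop:local}. If $\fS_\nu(F)\geq\delta$ and $N_F=0$, then
$|N_F-N_F^{\loc}|\geq\delta\mu/2$ by~\eqref{eq:lower}.
Propositions~\ref{prop:local} and~\ref{prop:variance} therefore give
\[
 \Prob(N_F>0)\geq\rho^{\loc}-\varepsilon
 -\frac4{\delta^2}\Bigl(2q^{-c_3\nu}+\frac q\mu\Bigr).
\]
We let $h\to\infty$, using~\eqref{eq:mu}, then $\nu\to\infty$, and finally
$\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The cases (I) and (II) cover every pair with $n\geq d^2$, apart from those
with $d<d_0$ and $n<n_0$. If $N_F>0$ then $V_F\to S$ has a section, and if
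there is a section then $F\in\VV^{\loc}(h)$. Both limits are therefore
equal to $\rho^{\loc}$, by Proposition~\ref{prop:main}. Since $m-d\geq3$,
Lemma~\ref{lem:rho} shows that each $\rho_P$ is positive and that
$\sum_P(1-\rho_P)$ converges. Hence $\rho^{\loc}>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
Take $S=\PP^2$ and $L=\cO(1)$. There are at most $2q^{2i}$ closed points of
degree $i$, and so Lemma~\ref{lem:rho} gives
\[
 1-\rho^{\loc}\leq4\sum_{i\geq1}q^{i(2+d-m)}\leq8q^{d+1-n}.
\]
This is less than $10^{-4}$ when $n\geq d+18$, which excludes only finitely
many further pairs. The corollary now follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Put $\lambda'=\min\{\lambda,3d\}$ and apply Proposition~\ref{prop:main} in
case (I), with $e=\lfloor\lambda'h\rfloor$. If $N_F>0$ then
$\mathfrak{M}(F)\leq\lambda h$, and if $\mathfrak{M}(F)$ is finite then
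$F\in\VV^{\loc}(h)$. The stated limit follows.
\end{proof}

\end{document}
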